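\documentclass[11pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle#1|}
\newcommand{\wid}{\operatorname{width}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\hc}{\mathrm{h.c.}}

\title{High-frequency approximation with optimal lifetime\\
for periodically driven quantum lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct an effective Hamiltonian and a micromotion operator for
periodically driven quantum chains by block diagonalizing the quasienergy
operator exactly on clusters that are too short to absorb a photon. The
construction converges uniformly in the system size, does not depend on the
driving phase, and agrees through third order with the van Vleck expansion of
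Eckardt and Anisimovas [New J.\ Phys.\ \textbf{17}, 093039 (2015)]. The remaining
time dependence has local strength
$\exp[-(\omega/\Delta)\ln\omega+O(\omega)]$, where $\Delta$ is the many-body
bandwidth per site of the time-averaged Hamiltonian. This improves on the
nonperturbative bounds $\exp(-c\omega)$ of prethermalization theory. An explicit
chain shows that the exponent is optimal, including its coefficient $1/\Delta$.
For two and more dimensions we prove that, in contrast, a lifetime exponential in
$\omega$ is the best that holds in general.
\end{abstract}

\section{Introduction}\label{sec:intro}

Floquet engineering rests on replacing a rapidly driven system by a static one
\cite{Eckardt17}. The standard tool is the high-frequency expansion of the
effective Hamiltonian and the micromotion operator \cite{Rahav,Goldman}. Eckardt
and Anisimovas \cite{EA} obtained it from van Vleck perturbation theory in the
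extended Floquet Hilbert space \cite{Sambe}. They also pointed out that the series
cannot be expected to converge for many interacting particles, because collective
excitations reach the photon energy $\omega$. From perturbative estimates for a
driven Hubbard model they suggested that the approximation survives for a time
exponential in $\omega$.

For bounded local interactions, a lifetime of at least $\exp(c\omega)$ has since
been proved \cite{MKS,KMS,ADHH1,ADHH2,Else}; see \cite{Review} for a review and
\cite{Gallone} for a recent static counterpart. The constant $c$ comes from
counting commutators. There are signs that chains do better. Nested commutators
grow more slowly in one dimension than in higher dimensions \cite{Araki,Bouch},
and this suppresses the linear response at high frequency faster than
exponentially \cite{ADH,Parker,AD}. The closest result to ours is that of
Avdoshkin and Dymarsky \cite{AD}. For an \emph{undriven} chain with bond terms of
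norm at most $\Lambda$, they bound the matrix elements of a local operator across
an energy $\omega$ by $\exp[-(\omega/2\Lambda)\ln\omega+O(\omega)]$. Such a bound
controls the lowest order in the driving amplitude. It gives neither an effective
Hamiltonian nor a bound on the dynamics at finite amplitude.

In this paper we determine the worst-case lifetime $\tau$ of the high-frequency
approximation, with no expansion in the driving amplitude. We prove that
\begin{equation}\label{eq:summary}
\ln\tau=\frac{\omega}{\Delta}\ln\omega+O(\omega)\quad(d=1),
\qquad\qquad
\ln\tau=\Theta(\omega)\quad(d\ge2).
\end{equation}
Here $\Delta$ is the bandwidth per site of the time-averaged Hamiltonian, so that
$\omega/\Delta$ is the number of sites needed to store one photon. The lower bound
for $d\ge2$ is that of \cite{MKS}. To our knowledge the other three bounds
contained in \eqref{eq:summary} are new. To reach the bound for $d=1$ we organize
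the block diagonalization by cluster length instead of by powers of $1/\omega$,
and we keep the exact energy denominators of every cluster. Working interval by
interval is an idea used by Fr\"ohlich and Pizzo for gapped static chains
\cite{FP}. Exact denominators appear, in an expansion in the driving amplitude,
in the Floquet Schrieffer--Wolff method of \cite{Wang}.

Section~\ref{sec:notation} fixes the notation, and Section~\ref{sec:block} states
the block diagonalization. Section~\ref{sec:HF} carries it out, using estimates
proved in Appendices~\ref{app:comm} and~\ref{app:conv}, and derives its dynamical
consequences. We compare with the van Vleck series in Section~\ref{sec:vV} and
treat a driven Fermi--Hubbard chain in Section~\ref{sec:example}.
Section~\ref{sec:opt} proves optimality in all dimensions, and
Section~\ref{sec:sum} gives a summary.

\section{Floquet theory and notation}\label{sec:notation}

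\subsection{Quasienergy operator and gauge transformations}

We set $\hbar=1$ and consider a Hamiltonian of period $T=2\pi/\omega$,
\begin{equation}
H(t)=\sum_m e^{im\omega t}H_m=H_0+V(t).
\end{equation}
Functions of time need only be bounded and measurable, and identities between
them hold for almost every $t$. An overbar denotes the average over a period.

In Floquet space the quasienergy operator $H(t)-i\partial_t$ has the blocks
$H_{m'-m}+\delta_{m'm}m\omega$, labeled by photon numbers. A periodic unitary
$U_F(t)$ transforms it into the quasienergy operator of
\begin{equation}\label{eq:gauge}
U_F^\dagger HU_F-iU_F^\dagger\dot U_F=H_F+R(t).
\end{equation}
We call $U_F$ the micromotion operator, the static part $H_F$ the effective
Hamiltonian, and $R$ the remainder. If $R=0$, the block diagonalization is exact.
In general the evolution operator $U(t)$ from time $0$ to time $t$ and its
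high-frequency approximation are
\begin{equation}\label{eq:evol}
U(t)=U_F(t)\tilde U(t)U_F^\dagger(0),\qquad
U_{\rm app}(t)=U_F(t)e^{-iH_Ft}U_F^\dagger(0),
\end{equation}
where $\tilde U$ is generated by $H_F+R(t)$.

For anti-hermitian $G(t)$ write $\cC_GA=[A,G]$. Then $e^{-G}Ae^G=e^{\cC_G}A$ and
$e^{-G}\partial_te^G=\int_0^1e^{s\cC_G}\dot G\,ds$. For any splitting $A+P$ of a
Hamiltonian it follows that
\begin{equation}\label{eq:Lie}
e^{-G}(A+P)e^G-ie^{-G}\partial_te^G
=A+\sum_{k\ge0}\frac{\cC_G^k}{k!}\Big(P+\frac{M}{k+1}\Big),
\qquad M=[A,G]-i\dot G.
\end{equation}

\subsection{Driven chains and their bandwidth}

Consider an open chain of $L$ sites with finite-dimensional local state spaces
and
\begin{equation}
H(t)=\sum_{j=1}^{L-1}h_j(t),
\end{equation}
where the hermitian term $h_j$ acts on sites $j$ and $j+1$. Ladders and
interactions of finite range take this form after grouping sites. Fermions are
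included through the Jordan--Wigner transformation.

A \emph{cluster} $X$ is an interval of at least two sites, and its \emph{length}
$|X|$ is its number of bonds. Let $H_{0,X}$ be the sum of the $\bar h_j$ inside
$X$. Let $\wid A$ be the difference between the largest and the smallest
eigenvalue of $A$. Our only assumption is that, for some $0\le\Delta\le2\Lambda$,
\begin{equation}\label{eq:assume}
\|h_j(t)\|\le\Lambda,\qquad \wid H_{0,X}\le|X|\Delta+4\Lambda
\quad\text{for all }j,\ t,\ X.
\end{equation}
The second condition always holds with $\Delta=\max_j\wid\bar h_j$. For a
translation-invariant chain it holds with the true bandwidth per site,
\begin{equation}
\Delta=\lim_{L\to\infty}L^{-1}\wid H_0 .
\end{equation}
To see this, let $W_n$ be the width for $n$ sites. Cutting one bond gives
$W_{n+m}\ge W_n+W_m-2\Lambda$. So $W_n-2\Lambda$ is superadditive, the limit
exists, and $W_{n+1}\le(n+1)\Delta+2\Lambda\le n\Delta+4\Lambda$.

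Extensive operators are always given together with a decomposition
$A=\sum_XA_X$, where $A_X$ acts on the cluster $X$. We put
\begin{equation}\label{eq:bracket}
\|A\|_n=\sup_{|X|=n}\sup_t\|A_X(t)\|,\qquad
[A,B]_Z=\sum_{X\cup X'=Z,\ X\cap X'\ne\emptyset}[A_X,B_{X'}].
\end{equation}
The part of $A$ on clusters of length at most $\ell$ is written $A_{\le}$.
Commutators never shorten a cluster, so $[A,B]_{\le}$ depends only on $A_{\le}$
and $B_{\le}$.

\section{Block diagonalization of the quasienergy operator}\label{sec:block}

The photon sectors of the whole chain overlap in energy. On a cluster of length
$n$, however, the sectors of $H_{0,X}-i\partial_t$ are separated by gaps of at
least
\begin{equation}
\gamma_n=\omega-4\Lambda-n\Delta .
\end{equation}
We show that the block diagonalization can be continued almost to the length at
which this gap closes. Let $c_0=2\times10^4$ and
\begin{equation}\label{eq:param}
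\eta=\frac{300\Lambda}{\omega},\qquad
\ell=\Big\lfloor\frac{\omega-c_0\Lambda}{\Delta+c_0\Lambda^2/\omega}\Big\rfloor,
\qquad \varepsilon=\eta^{\ell-1}.
\end{equation}
We also need the leading van Vleck generator \cite{EA},
\begin{equation}\label{eq:S}
S(t)=-\sum_{m\ne0}\frac{e^{im\omega t}}{m\omega}H_m .
\end{equation}

\begin{theorem}\label{thm:main}
Assume \eqref{eq:assume} and $\omega\ge2c_0\Lambda$. There is a periodic
anti-hermitian operator $G=\sum_{|X|\le\ell}G_X$ with $\bar G_X=0$ such that
$U_F=e^Se^G$ satisfies \eqref{eq:gauge} with
\begin{equation}
H_F=H_0+\sum_{|X|\le\ell}F_X,\qquad R(t)=\sum_{|X|>\ell}F_X(t).
\end{equation}
The terms $F_X$ with $|X|\le\ell$ are independent of time and of the driving
phase. For every $L$,
\begin{align}
\|G\|_n&\le\eta^{\max(n-1,2)},\qquad
\|F\|_n\le\Lambda\,\eta^{\max(n-1,1)} &&(n\le\ell),\label{eq:short}\\
\|F\|_n&\le\Lambda\,\varepsilon\,2^{\ell-n} &&(n>\ell).\label{eq:long}
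\end{align}
Each $G_X$ and $F_X$ depends only on the $h_j$ inside $X$.
\end{theorem}

In particular, chains with at most $\ell$ bonds are block diagonalized exactly.
For $\Delta>0$ we have $\ell=\omega/\Delta-O(1)$ and
\begin{equation}\label{eq:exponent}
\ln\frac1\varepsilon=\frac{\omega}{\Delta}\ln\frac{\omega}{\Lambda}
-O\Big(\frac\omega\Delta\Big).
\end{equation}
Here and below, asymptotic statements refer to $\omega\to\infty$ at fixed
$\Lambda$ and $\Delta$. The shape and the amplitude of the drive do not affect the
leading term. If $\Delta=0$, for example when $H_0=0$, then $\ln(1/\varepsilon)$
is of order $\omega^2\ln\omega$.

\section{High-frequency approximation from a convergent iteration}\label{sec:HF}

In this section and in Appendices~\ref{app:comm} and~\ref{app:conv} we set
$\Lambda=1$. The hypothesis on $\omega$ gives $\eta<1/100$ and $\ell\ge3$.

\subsection{Micromotion}

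Let $\cJ$ be the operation that removes the mean of a periodic function and
divides its $m$th Fourier component by $m\omega$. Its $k$th power is a convolution
with $\sum_{m\ne0}e^{im\omega t}(m\omega)^{-k}$. The mean modulus of this kernel is
at most its root mean square, which is $\sqrt{2\zeta(2k)}\,\omega^{-k}$. Hence, in
the supremum norm,
\begin{equation}\label{eq:J}
\|\cJ^k\|\le2\omega^{-k}.
\end{equation}
In particular $S=-\cJ H$ consists of bond terms with $\|S\|_1\le2/\omega$.

We first transform with $e^S$. Since $i\dot S=V$, equation \eqref{eq:Lie} with
$A=0$ turns $H$ into $H_0+P$, where
\begin{equation}\label{eq:P}
P=\sum_{k\ge1}\frac{\cC_S^k}{k!}\,\frac{kH+H_0}{k+1}.
\end{equation}
This step weakens the drive by a factor of order $1/\omega$. It matters because
the original drive, summed over a cluster of length $\ell$, can be as large as
$\omega$.

The second transformation uses the exact denominators of each cluster. For a
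hermitian $Y=Y_{\le}$ whose terms have zero mean, define $G=G[Y]$ by
\begin{equation}\label{eq:hom}
[H_{0,X},G_X]-i\dot G_X=Y_X,\qquad \bar G_X=0 .
\end{equation}
In Fourier components this reads
$(m\omega+\operatorname{ad}H_{0,X})G_{X,m}=Y_{X,m}$. The norm of
$\operatorname{ad}H_{0,X}=[H_{0,X},\,\cdot\,]$ is at most $\wid H_{0,X}<\omega$.
The solution is therefore unique, and it is given by
$G_X=\sum_{k\ge0}(-\operatorname{ad}H_{0,X})^k\cJ^{k+1}Y_X$. It is anti-hermitian,
because $-G_X^\dagger$ solves the same equation. Summing the geometric series with
\eqref{eq:J} gives
\begin{equation}\label{eq:inverse}
\|G\|_n\le2\|Y\|_n/\gamma_n .
\end{equation}

The commutator of $G_X$ with the full $H_0$ contains, besides
\eqref{eq:hom}, only the two bonds adjacent to $X$. Thus
\begin{equation}\label{eq:B}
M=[H_0,G]-i\dot G=Y+B,\qquad \|B\|_1=0,\qquad \|B\|_{n+1}\le4\|G\|_n .
\end{equation}
This is where the dimension enters. Extending a cluster by one bond costs a factor
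$O(1/\gamma_n)$, and no factor $n$ counts the places at which it can grow.

\subsection{Effective Hamiltonian}

By \eqref{eq:Lie}, the transformation $e^G$ turns $H_0+P$ into $H_0+F$ with
\begin{equation}\label{eq:F}
F=P+Y+N[Y],\qquad
N[Y]=B+\sum_{k\ge1}\frac{\cC_G^k}{k!}\Big(P+\frac{M}{k+1}\Big).
\end{equation}
Let $\Pi A=(A-\bar A)_{\le}$ be the oscillating part of $A$ on short clusters. All
terms of $F_{\le}$ are static exactly when
\begin{equation}\label{eq:fixed}
Y=\Phi(Y):=-\Pi\big(P+N[Y]\big).
\end{equation}
Appendix~\ref{app:conv} shows that $\Phi$ maps a ball around $Y=0$ into itself and
contracts distances by a factor $1/2$, in a norm with weights independent of $L$.
The iteration $Y\mapsto\Phi(Y)$, started at $Y=0$, therefore converges
geometrically to the unique fixed point in this ball. The effective Hamiltonian is
\begin{equation}\label{eq:HF}
H_F=H_0+\big(\,\overline{P+N[Y]}\,\big)_{\le}.
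\end{equation}
The bounds \eqref{eq:short} and \eqref{eq:long} are proved in the same appendix.
Every operation above builds a term on $X$ out of terms on subclusters of $X$.
This proves the last statement of Theorem~\ref{thm:main}.

\subsection{Role of the driving phase}

All steps of the iteration commute with a shift $t\to t-t'$. Such a shift
translates $S$, $G$ and $R$ in time and leaves the static terms $F_X$ unchanged.
This completes the proof of Theorem~\ref{thm:main}. For the same reason, a product
of on-site unitaries or a reflection that maps the bond terms onto their
time-shifted copies is an exact symmetry of $H_F$. The construction is thus free
of the spurious symmetry breaking that Ref.~\cite{EA} found in the truncated
Floquet--Magnus series.

\subsection{Energy absorption and time evolution}\label{sec:dyn}

Let $C$ denote absolute constants. Under the hypotheses of
Theorem~\ref{thm:main} we show that, for all $t\ge0$,
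\begin{align}
L^{-1}\|U^\dagger(t)H_0U(t)-H_0\|
&\le C\Lambda\,(\eta+\ell\varepsilon\Lambda t),\label{eq:energy}\\
\|U^\dagger(t)OU(t)-U_{\rm app}^\dagger(t)OU_{\rm app}(t)\|
&\le C\|O\|\,\varepsilon\Lambda t\,(\ell+r+\Lambda t),\label{eq:local}
\end{align}
where $O$ acts on $r$ consecutive sites and $\Lambda$ has been restored. These are
operator bounds, so they hold for every initial state. The two arguments are
standard \cite{ADHH1}, and we give them for completeness.

A cluster of length $n$ meets at most $n+m+1$ clusters of length $m$. By
\eqref{eq:short} and \eqref{eq:long},
\[
\|[R,H_F]\|\le CL\sum_{n>\ell}n\,\varepsilon\,2^{\ell-n}\le CL\ell\varepsilon .
\]
It follows that $\|\tilde U^\dagger H_F\tilde U-H_F\|\le CL\ell\varepsilon t$.
Moreover, at all times,
\[
\|U_F^\dagger H_0U_F-H_F\|\le\|[H_0,S]\|+\|[H_0,G]\|+\|H_F-H_0\|\le CL\eta .
\]
Together with \eqref{eq:evol}, these two estimates give \eqref{eq:energy}.

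For \eqref{eq:local} fix $t$ and put
$O(s)=e^{iH_Fs}U_F^\dagger(t)OU_F(t)e^{-iH_Fs}$. Differentiating
$\tilde U^\dagger(s)O(t-s)\tilde U(s)$ bounds the left side of \eqref{eq:local} by
$\int_0^t\|[R(s),O(t-s)]\|\,ds$. The operator $O(s)$ results from $O$ by evolving
with $H_F$, $iG(t)$ and $iS(t)$ for a total time $s+2$. The terms of these three
Hamiltonians have norm at most $2\cdot100^{1-|X|}$. For such interactions the
Lieb--Robinson bound \cite{NSY} states that
\[
\|[O',O(s)]\|\le C\|O'\|\|O\|\,e^{C(s+2)-D}
\]
if $O'$ acts on an interval at distance $D\ge1$ from that of $O$. We use the
trivial bound $2\|O'\|\|O\|$ when $D\le C(s+2)$. The terms of $R$ of length $n$
then contribute at most $C\|O\|\varepsilon2^{\ell-n}(n+r+t)$ to the integrand.
Summing over $n>\ell$ and integrating gives \eqref{eq:local}.

\section{Relation to the van Vleck expansion}\label{sec:vV}

Equation \eqref{eq:HF} is not a truncated power series, but its leading terms are
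the familiar ones. We again set $\Lambda=1$. By \eqref{eq:short}, clusters of
length at least four contribute $O(\eta^3)$ per site. On the shorter clusters,
Appendix~\ref{app:conv} gives $P,M=O(\eta)$ and $G=O(\eta^2)$. Since $\bar B=0$,
the mean of $N$ is $O(\eta^3)$ there. The terms $k\ge3$ of \eqref{eq:P} are also
$O(\eta^3)$. Up to $O(\eta^3)$ per site we are left with
\[
H_F=H_0+\tfrac12\overline{[V,S]}+\tfrac12\overline{[[H_0,S],S]}
+\tfrac13\overline{[[V,S],S]} .
\]
Inserting \eqref{eq:S} gives
\begin{equation}
H_F=H_0+\sum_{m\ne0}\bigg(\frac{H_mH_{-m}}{m\omega}
+\frac{[H_{-m},[H_0,H_m]]}{2(m\omega)^2}
+\sum_{m'\ne0,m}\frac{[H_{-m'},[H_{m'-m},H_m]]}{3mm'\omega^2}\bigg)
+O(L\eta^3).
\end{equation}
These are exactly the three orders computed in \cite{EA}. The error $\varepsilon$
belongs to the resummed operator \eqref{eq:HF}. We do not claim that a truncation
of the power series attains it.

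\section{Example: Strongly driven Fermi--Hubbard chain}\label{sec:example}

Consider spin-$1/2$ fermions subject to a sinusoidal force of amplitude $K$. In
the frame moving with the lattice,
\begin{equation}
H(t)=-J\sum_{j,\sigma}\big(e^{i(K/\omega)\sin\omega t}
c^\dagger_{j+1,\sigma}c_{j,\sigma}+\hc\big)
+U\sum_j\big(n_{j\uparrow}-\tfrac12\big)\big(n_{j\downarrow}-\tfrac12\big),
\end{equation}
with $J,U>0$. Assign the interaction on site $j$ to bond $j$, and that on site $L$
to the last bond. Then $\Lambda=2J+U/2$ is admissible for every $K$.

The time average has the tunneling $J_{\rm eff}=J\,\mathrm{J}_0(K/\omega)$, where
$\mathrm{J}_0$ is the Bessel function. On a cluster of length $n$ its kinetic part
has the width
\[
2\sum_{k=1}^{n+1}\Big|2J_{\rm eff}\cos\frac{\pi k}{n+2}\Big|
\le\frac{8}{\pi}|J_{\rm eff}|\,(n+2),
\]
and the interaction has width at most $(n+1)U/2$. So \eqref{eq:assume} holds with
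\begin{equation}
\Delta=\frac U2+\frac{8J}{\pi}\,\big|\mathrm{J}_0(K/\omega)\big| .
\end{equation}
At any filling, and for any fixed ratio $K/\omega$, the energy density is
therefore conserved up to $o(1)$ for times
$\exp[(\omega/\Delta)\ln(\omega/\Lambda)-O(\omega/\Delta)]$. At a zero of
$\mathrm{J}_0$ the coefficient of the logarithm is $2\omega/U$. This is the number
of sites occupied by the $\omega/U$ doublon--hole pairs that store one photon.

\section{Role of resonances}\label{sec:opt}

We now show that the lifetime cannot be improved. Define the \emph{heating time}
as the first time at which $\langle H_0\rangle$ has changed by a given amount per
site. For chains we take this amount to be $\Delta/5$. Let $\tau_1(\omega)$ be the
infimum of the heating time over all chains obeying \eqref{eq:assume} and all
initial states. For $d\ge2$ we take the amount $\Lambda/25$. Let $\tau_d(\omega)$
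be the infimum over all nearest-neighbor Hamiltonians on boxes in $\mathbb Z^d$
with bond terms of norm at most $\Lambda$, and over all initial states.

\begin{theorem}\label{thm:opt}
Fix $0<\Delta\le2\Lambda$. As $\omega\to\infty$,
\begin{equation}
\ln(\Lambda\tau_1)=\frac\omega\Delta\ln\frac\omega\Lambda
+O\Big(\frac\omega\Delta\Big).
\end{equation}
For each $d\ge2$ there is $c_d>0$ such that, for all large $\omega$,
\begin{equation}
c_d\,\frac\omega\Lambda\le\ln(\Lambda\tau_d)\le28\,\frac\omega\Lambda .
\end{equation}
The upper bounds are attained, in arbitrarily large systems, by
translation-invariant bond terms with a fixed local dimension, harmonic driving
with an amplitude bounded away from zero, and product initial states.
\end{theorem}

The lower bound for $d=1$ follows from \eqref{eq:exponent} and \eqref{eq:energy}.
For $d\ge2$ we use the theorem of Mori, Kuwahara and Saito \cite{MKS}. Suppose
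that $H$, $H_0$ and $V$ consist of $k$-body terms whose norms add up to at most $g$
on each site. Then, at multiples of $T$, the energy per site has changed by at
most $16g^2k\,2^{-n_0}t+O(T)$, where $n_0=\lfloor1/(8gkT)-1\rfloor$. Here $k=2$ and
$g=4d\Lambda$. Within one period the energy per site changes by $O(T)$. This gives
the lower bound, and it remains to construct the examples.

\subsection{Resonant blocks}

In both examples the initial state splits the lattice into identical blocks that
evolve independently. Each block has the following form.

\begin{lemma}\label{lem:res}
Let $A$ be a hermitian matrix with largest eigenvalue $E>1/2$. Let $\phi$ be a
corresponding unit eigenvector and $\ket1$ a unit vector with
$\phi_1=\langle1|\phi\rangle\ne0$. Adjoin an orthogonal state $\ket\emptyset$ with
$A\ket\emptyset=0$, and let
\[
H(t)=A+\tfrac12\big(e^{-i\omega t}\ket1\bra\emptyset+\hc\big).
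\]
There are a frequency with $|\omega-E|\le1/2$ and a time $t\le4/|\phi_1|$ at which
the state evolved from $\ket\emptyset$ has $\langle A\rangle\ge\omega/4-1/2$.
\end{lemma}

\begin{proof}
Multiplying the amplitude of $\ket\emptyset$ by $e^{-i\omega t}$ makes the
Hamiltonian static,
\[
H_{\rm rot}=A+\omega\ket\emptyset\bra\emptyset
+\tfrac12\big(\ket1\bra\emptyset+\hc\big).
\]
As $\lambda$ runs from $E$ to $\infty$, the norm of $(\lambda-A)^{-1}\ket1$ falls
from $\infty$ to $0$. Choose $\lambda$ so that it equals $2$. Then
$|\phi_1|/2\le\lambda-E\le1/2$. Put
\[
\omega=\lambda-\tfrac14\bra1(\lambda-A)^{-1}\ket1 .
\]
The subtracted term lies in $(0,1/2]$, so $|\omega-E|\le1/2$. The vector
$\ket\emptyset+\frac12(\lambda-A)^{-1}\ket1$ is an eigenvector of $H_{\rm rot}$
with eigenvalue $\lambda$, and it has half of its weight on $\ket\emptyset$. By
interlacing, all other eigenvalues $\lambda_k$ are at most $E$. Their weights $p_k$
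on $\ket\emptyset$ add up to $1/2$. The survival probability thus obeys
\[
p(t)=\Big|\tfrac12+\sum_kp_ke^{i(\lambda-\lambda_k)t}\Big|^2
\le\tfrac12+\sum_kp_k\cos[(\lambda-\lambda_k)t].
\]
Since $\lambda-\lambda_k\ge|\phi_1|/2$, its average over $0\le t\le4/|\phi_1|$ is at
most $3/4$. So $p(t)\le3/4$ at some such time. Finally,
$\langle H_{\rm rot}\rangle=\omega$ is conserved, which gives
$\langle A\rangle\ge\omega(1-p)-1/2$.
\end{proof}

\subsection{One dimension}

Use units with $\Delta=1$. Give each site the four states $s,0,a,1$, and take on
every bond
\begin{equation}\label{eq:chain}
h(t)=\ket{11}\bra{11}+\ket+\bra++\ket{\chi(t)}\bra{\chi(t)}-\tfrac12,
\end{equation}
with
\[
\ket+=\frac{\ket{a0}+\ket{1a}}{\sqrt2},\qquad
\ket{\chi(t)}=\frac{\ket{s0}+e^{-i\omega t}\ket{sa}}{\sqrt2}.
\]
The three vectors are orthonormal, so $\|h\|=1/2\le\Lambda$ and $\wid\bar h\le1$.
Hence \eqref{eq:assume} holds. The model is a Feynman clock \cite{Feynman} with a
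linear potential. The drive creates a head $a$ next to a source $s$, and the head
leaves one unit of energy behind at each step.

Start from a product of blocks $\ket\emptyset=\ket{s\,0^n}$ with $n\ge3$. The bonds
between blocks contribute only a constant. Each block stays in the span of
$\ket\emptyset$ and
\[
\ket k=\ket{s\,1^{k-1}a\,0^{n-k}},\qquad 1\le k\le n .
\]
If energies are measured from that of $\ket\emptyset$, the block has the form of
Lemma~\ref{lem:res}. The matrix $A$ is tridiagonal, with off-diagonal entries
$1/2$ and diagonal entries
\[
A_{11}=\tfrac12,\qquad A_{kk}=k-\tfrac32\quad(1<k<n),\qquad A_{nn}=n-2 .
\]
The last diagonal entry and the row sums give $n-2\le E\le n-1$.

By the Perron--Frobenius theorem we may take $\phi$ positive. The eigenvalue
equation then gives $E\phi_k\ge\phi_{k+1}/2$. Some component of $\phi$ is at least
$n^{-1/2}$, so $\phi_1\ge(2n)^{-n}$. Lemma~\ref{lem:res} provides a frequency
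$\omega_n\in[n-5/2,\,n-1/2]$ and a time $t\le4(2n)^n$ at which every block has
absorbed at least $\omega_n/4-1/2$. This is $1/4-O(1/n)$ per site.

For an arbitrary large $\omega$ choose $n=\lceil\omega+5/2\rceil$, and replace
$H(t)$ by $\vartheta H(\vartheta t)$ with $\vartheta=\omega/\omega_n$. Then
$\vartheta\le1$ and $\vartheta\to1$. The rescaled chain obeys \eqref{eq:assume}
and has frequency $\omega$. It absorbs more than $1/5$ per site within the time
$4(2n)^n/\vartheta=\exp[\omega\ln\omega+O(\omega)]$. This proves
Theorem~\ref{thm:opt} for $d=1$.

The derivation of \eqref{eq:energy} used only the bounds on $S$, $G$ and $F$.
Consequently no other micromotion operator obeying such bounds, with $\ell$
polynomial in $\omega$, can improve on \eqref{eq:exponent} for all chains.

\subsection{Two and more dimensions}

In the chain, the $n$ excitations must be created in a single order. In the plane
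they can grow along a tree, in many orders that interfere constructively. Bouch
\cite{Bouch} discovered that lattice trees with $n$ sites can have $n!/C^n$ growth
orders, and he used them to show that evolution in complex time can diverge. We
need a tree of this kind that fills a square.

Appendix~\ref{app:tree} constructs a spanning tree of the $q\times q$ square, with
$n=q^2$ sites and its root in a corner. The parent of every other site $x$ is
$x-e_1$ or $x-e_2$. If $b(x)$ is the number of sites in the branch starting at
$x$, including $x$, then
\begin{equation}\label{eq:hooks}
\prod_xb(x)\le e^{6n}.
\end{equation}

Give each site a conserved label $\sigma\in\{0,1,2\}$ and three bits
$(o,f_1,f_2)$. The bit $o$ is an occupation, and $f_i$ will record whether a child
in direction $e_i$ is occupied. On the bond from $x$ to $y=x+e_i$, for $i=1,2$, take
\begin{equation}\label{eq:plane}
h_{xy}(t)=\tfrac12\delta_{\sigma_y,i}
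\big(f_{x,i}+\Gamma_{xy}+\Gamma_{xy}^\dagger\big)
+\tfrac12\delta_{i,1}\delta_{\sigma_x,0}
\big(e^{-i\omega t}\ket{100}\bra{000}_x+\hc\big).
\end{equation}
The operator $\Gamma_{xy}$ vanishes unless $o_x=1$, $f_{x,i}=0$ and the bits of $y$
are $000$. In that case it sets $f_{x,i}=1$ and changes the bits of $y$ to $100$.
The first term of \eqref{eq:plane} has norm at most $1$, and $\|h_{xy}\|\le3/2$.
For $d>2$ we put no interaction in the other directions.

Tile the planes with squares. In the initial state all bits vanish, each root has
$\sigma=0$, and every other site has $\sigma=i$ if its parent lies in direction
$-e_i$. Only the $n-1$ tree bonds of each square are then active. A square stays in
the span of its initial state $\ket\emptyset$ and the states $\ket I$, where $I$
is an occupied subtree containing the root. The drive acts only when no child of
the root is occupied. It therefore couples $\ket\emptyset$ only to
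$\ket1=\ket{\{\text{root}\}}$, and Lemma~\ref{lem:res} applies. The matrix $A$ has
diagonal entries $(\#I-1)/2$, and entries $1/2$ between subtrees that differ by one
leaf. Thus $(n-1)/2\le E\le n-1$.

Take $\phi$ nonnegative. There are at most $2^n$ subtrees, so
$\phi_I\ge2^{-n/2}$ for some $I$. Let this subtree have $k+1$ sites. By the hook
formula for trees \cite{Knuth}, the number of orders in which it can be grown from
the root is $(k+1)!$ divided by the product of its branch sizes. This product is
at most the one in \eqref{eq:hooks}. All entries of $A$ are nonnegative, so
\[
E^k\phi_1=(A^k\phi)_1\ge2^{-k}\,k!\,e^{-6n}\,\phi_I .
\]
Since $(2E)^k/k!\le e^{2E}\le e^{2n}$, we obtain $\phi_1\ge e^{-9n}$.
Lemma~\ref{lem:res} provides a frequency $\omega_q\in[n/2-1,\,n]$ at which the
energy rises by at least $1/8-O(1/n)$ per site within the time $4e^{9n}$.

Finally set $\Lambda=1$ and let $\omega$ be large. Choose the smallest $q$ with
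$q^2/2-1\ge3\omega/2$, so that $n=(3+o(1))\omega$. Rescale as before, with
$\vartheta=\omega/\omega_q$. Then $1/3-o(1)\le\vartheta\le2/3$, so the bond terms
have norm at most $1$. The energy rises by at least $1/24-o(1)$ per site within
the time $4e^{9n}/\vartheta\le e^{28\omega}$. This completes the proof of
Theorem~\ref{thm:opt}.

\section{Summary}\label{sec:sum}

We have replaced the formal block diagonalization of the quasienergy operator by
a convergent one on all clusters up to length $\omega/\Delta-O(1)$. For chains,
the resulting effective Hamiltonian is conserved for a time
$\exp[(\omega/\Delta)\ln\omega-O(\omega)]$, and it describes local observables for
the square root of that time. The first exponent cannot be improved. In higher
dimensions the logarithm is absent in the worst case.

These results are asymptotic. We have not optimized the numerical constants, and
the threshold in Theorem~\ref{thm:main} lies far above experimental frequencies.
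The examples of Section~\ref{sec:opt} absorb a finite energy density coherently,
and generic systems may heat more slowly. The optimal coefficient for $d\ge2$
remains open. So does the case of bosons with unbounded occupation numbers.

\appendix

\section{Weights and commutator estimates}\label{app:comm}

We weight a cluster with the product of the gaps encountered while it grows.
Define
\[
\rho_n=\begin{cases}\gamma_n/100,&n\le\ell,\\ 2,&n>\ell,\end{cases}
\qquad w_n=\rho_1\cdots\rho_n,\qquad
v_1=\rho_1,\qquad v_n=w_{n-1}\quad(n\ge2).
\]
By \eqref{eq:param}, $\gamma_\ell\ge c_0-4+c_0\ell/\omega$. Also
$\gamma_1\ge\omega/2$. Therefore $\rho_n$ is nonincreasing, and
\begin{equation}\label{eq:rho}
2\le\rho_n\le\omega/100,\qquad \rho_\ell\ge199,\qquad \rho_1\rho_\ell\ge\ell .
\end{equation}
It follows that
\begin{equation}\label{eq:v}
v_n\ge\rho_1,\qquad v_{n+1}\le\rho_nv_n,\qquad v_{n+i}\le v_nw_i,\qquad
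w_n\le\rho_nv_n .
\end{equation}

Since $\gamma_n$ is affine in $n$ and $\gamma_\ell>0$, we have
$\gamma_n\ge(\omega-4)(\ell-n)/\ell$ for $n\le\ell$. With
$\ell!\ge\ell^\ell e^{1-\ell}$ this gives
\[
w_{\ell-1}\ge\Big(\frac{\omega-4}{100}\Big)^{\ell-1}\frac{\ell!}{\ell^\ell}
\ge\Big(\frac{\omega-4}{100\,e}\Big)^{\ell-1}\ge\eta^{-(\ell-1)} .
\]
The geometric mean $w_n^{1/n}$ is nonincreasing, so
\begin{equation}\label{eq:w}
w_n\ge\eta^{-n}\qquad(1\le n\le\ell-1).
\end{equation}
Thus the closing of the gap costs only a constant factor per bond.

We use one norm for Hamiltonians and another for generators,
\[
|A|=\sum_nv_n\|A\|_n,\qquad |G|_*=\sum_{n\le\ell}\rho_nv_n\|G\|_n .
\]

\begin{lemma}\label{lem:comm}
If $G=G_{\le}$ and all terms of $A$ have length at most $n$, then
\[
|[A,G]|\le10\max(1,n/\ell)\,|A|\,|G|_* .
\]
\end{lemma}

\begin{proof}
By the triangle inequality we may assume that $A$ has only terms of length $n$ and
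$G$ only terms of length $m\le\ell$. Each pair in \eqref{eq:bracket} has norm at
most $2\|A\|_n\|G\|_m$. We count the pairs with a given union $Z$, and state their
contributions in units of $|A||G|_*=v_n\rho_mv_m\|A\|_n\|G\|_m$.

(i) If neither cluster contains the other, then $|Z|=n+i$ with $1\le i\le m$, and
there are at most two pairs. By \eqref{eq:rho} and \eqref{eq:v},
$v_{n+i}\le v_nw_i\le2^{i-m}v_n\rho_mv_m$. The sum over $i$ contributes at most $8$.

(ii) If $|Z|=n\ge m$, there are at most $n$ pairs. They contribute at most
$2n/(\rho_mv_m)\le2n/(\rho_\ell\rho_1)\le2n/\ell$.

(iii) If $|Z|=m>n$, there are at most $\ell$ pairs. They contribute at most
$2\ell/(\rho_mv_n)\le2$.

Cases (ii) and (iii) exclude each other, and the claim follows.
\end{proof}

We also need a bound on the operator $P$ of \eqref{eq:P}. With $u=4/\omega$,
counting interior and adjacent bonds gives
\[
\|[A,S]\|_n\le u\,\big(n\|A\|_n+2\|A\|_{n-1}\big).
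\]
On the generating function $\sum_n\|A\|_nz^n$, the map $\cC_S$ is thus majorized by
$u(z\partial_z+2z)$. This is the usual count for chains \cite{Araki,AD}. The
operators $(kH+H_0)/(k+1)$ consist of bond terms of norm at most $1$. So $P$ is
majorized, coefficient by coefficient, by
\[
\big(e^{u(z\partial_z+2z)}-1\big)z=ze^u\exp[2z(e^u-1)]-z .
\]
For $\omega\ge2c_0$ this gives
\[
\|P\|_1\le\frac{4.01}{\omega},\qquad
\|P\|_n\le\frac{1.001}{(n-1)!}\Big(\frac{8.02}{\omega}\Big)^{n-1}\quad(n\ge2).
\]
Using $v_n\le(\omega/100)^{\max(n-1,1)}$ we find
\begin{align}
|P|&\le0.0401+1.001\,(e^{0.0802}-1)<0.13,\label{eq:P1}\\
\sum_n2^nv_n\|P\|_n&\le0.0802+2.002\,(e^{0.1604}-1)<0.5 .\label{eq:P2}
\end{align}

\section{Convergence of the iteration and size of the remainder}\label{app:conv}

The hermitian families $Y=Y_{\le}$ with terms of zero mean form a real Banach space
under $|\cdot|$. The map $\Phi$ preserves this space, because the commutator of a
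hermitian and an anti-hermitian operator is hermitian. The operators $G$, $B$ and
$M$ depend linearly on $Y$. By \eqref{eq:inverse}, \eqref{eq:B} and \eqref{eq:v},
\begin{equation}\label{eq:lin}
|G|_*\le0.02\,|Y|,\qquad |B|\le4|G|_*\le0.08\,|Y|,\qquad |M|\le1.08\,|Y| .
\end{equation}

\paragraph{Fixed point.}
Let $|Y|\le1/2$. Then $10|G|_*\le0.1$, and $|P+M/(k+1)|\le0.13+0.27=0.4$ for
$k\ge1$. To compute $N_{\le}$ we may discard the clusters longer than $\ell$ before
each commutator. Lemma~\ref{lem:comm} then applies with the constant $10$, and
\[
|N[Y]_{\le}|\le0.04+0.4\,(e^{0.1}-1)<0.09 .
\]
Since $|\Pi A|\le2|A_{\le}|$, we get $|\Phi(Y)|\le2(0.13+0.09)<1/2$.

Now take $Y,Y'$ in the same ball and put $\delta=|Y-Y'|$. In each term of
\eqref{eq:F} replace the factors one at a time, and use \eqref{eq:lin}. The changes
of $B$, of the factors $\cC_G$, and of $M$ give, in this order,
\[
|N[Y]_{\le}-N[Y']_{\le}|
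\le\big[0.08+0.2\cdot0.4\,e^{0.1}+0.54\,(e^{0.1}-1)\big]\delta\le0.23\,\delta .
\]
Hence $|\Phi(Y)-\Phi(Y')|\le\delta/2$. By Banach's theorem, \eqref{eq:fixed} has a
unique solution in the ball, and the iteration converges to it.

\paragraph{Short clusters.}
At the fixed point $F_{\le}$ is the mean of $(P+N)_{\le}$, so $|F_{\le}|<1$. Also
$|P|$, $|M|$ and $|G|_*$ are smaller than $1$. For $n\le\ell$, the norms $\|F\|_n$,
$\|P\|_n$ and $\|M\|_n$ are therefore at most $1/v_n$, and
$\|G\|_n\le1/(\rho_nv_n)$. With \eqref{eq:w} this proves \eqref{eq:short}, as well
as the estimates used in Section~\ref{sec:vV}.

\paragraph{Long clusters.}
Let $A$ have only terms of length $n$, and put $\mu=\max(1,n/\ell)$. The terms of
$\cC_G^iA$ have length at most $n+i\ell$. Lemma~\ref{lem:comm} therefore gives
\[
\sum_{k\ge0}\frac{|\cC_G^kA|}{k!}
\le|A|\sum_{k\ge0}\frac{\mu(\mu+1)\cdots(\mu+k-1)}{k!}\,10^{-k}
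=\Big(\frac{10}{9}\Big)^{\mu}|A| .
\]
For the terms of $P$ we use $(10/9)^\mu\le2^n$ and \eqref{eq:P2}. The terms of $M$
have length at most $\ell+1$, so $\mu\le2$ for them. Thus the full series
\eqref{eq:Lie} for $F$ converges absolutely, and
\[
|F|\le0.5+0.54\,(10/9)^2<2 .
\]
For $n>\ell$ we have $v_n=w_{\ell-1}\rho_\ell\,2^{n-1-\ell}$. By \eqref{eq:rho} and
\eqref{eq:w},
\[
\|F\|_n\le\frac2{v_n}=\frac4{\rho_\ell}\,\frac{2^{\ell-n}}{w_{\ell-1}}
\le2^{\ell-n}\eta^{\ell-1},
\]
which is \eqref{eq:long}.

\section{A spanning tree with small branches}\label{app:tree}

Consider the sites $x=(x_1,x_2)$ with $0\le x_1,x_2<q$, and let the origin be the
root. Let $\nu(j)$ be the number of factors $2$ in $j$, with $\nu(0)=\infty$. For
$x\ne0$ define the parent of $x$ to be $x-e_1$ if $\nu(x_1)\le\nu(x_2)$, and
$x-e_2$ otherwise. The coordinate that is lowered is never zero, and $x_1+x_2$
decreases. So this rule defines a spanning tree.

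Call $r(x)=\max\{\nu(x_1),\nu(x_2)\}$ the rank of $x$. A coordinate that attains
the maximum is kept in passing to the parent. Hence the rank never decreases
toward the root. The branch starting at a site of finite rank $r$ is thus a
connected set of sites of rank at most $r$. It avoids all lines on which a
coordinate is divisible by $2^{r+1}$, and so $b(x)\le4^{r+1}$.

For $k\ge1$, at most $2q^2/2^k$ sites have a finite rank of at least $k$. The sum
of $r(x)+1$ over all sites of finite rank is therefore at most
$q^2+\sum_{k\ge1}2q^2/2^k=3q^2$. Fewer than $2q$ sites have infinite rank, and for
them $b(x)\le q^2$. Using $\ln q\le q/e$ we conclude that
\[
\sum_x\ln b(x)\le3q^2\ln4+4q\ln q\le\big(3\ln4+4/e\big)q^2<6q^2,
\]
which is \eqref{eq:hooks}.

\end{document}
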